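# The cigar singularity of the logarithmic diffusion equation for arbitrary finite-mass data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the extinction profile of every finite-mass maximal solution of $u_t=\Delta\log u$ in $\mathbb R^2$, with relative error $O(T-t)$ uniformly in the whole plane. No symmetry, monotonicity, decay or curvature assumption is made. The singularity is always of Type II and is modelled on the cigar soliton. For compactly supported data we find the exact extinction law; when the support is connected, its constant is given by the logarithmic capacity of the support. We also give a necessary and sufficient condition for the asymptotics of King, Daskalopoulos–del Pino–Sesum and Hui, and show that the curvature can blow up arbitrarily fast.

## 1. Introduction

A *maximal solution* is a smooth function $u>0$ on $\mathbb R^2\times(0,T)$, $T<\infty$, such that
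$$u_t=\Delta\log u,\qquad \int_{\mathbb R^2}u(x,t)\,dx=4\pi(T-t).\tag{1.1}$$
Equivalently, $u|dx|^2$ is a complete Ricci flow of finite area with extinction time $T$. Its scalar curvature is $R=-u_t/u$, and we put $R_{\max}(t)=\sup_xR(x,t)$.

Every nonatomic measure $u_0$ of mass $4\pi T$, in particular every nonnegative $L^1$ function of that mass, is the weak initial value of exactly one maximal solution [TY2, Theorem 1.1]; see [DP1] for earlier work. "Initial datum" always means such a measure.

### Previous results

Put $\beta(t)=(T-t)^2/u(0,t)$. The known asymptotics as $t\uparrow T$ are
$$\frac{u(\beta^{1/2}X,t)}{u(0,t)}\to\frac1{1+\frac{T+\mu}2|X|^2}\quad\text{locally uniformly},\tag{1.2}$$
$$\frac{|x|^2u(x,t)}{(T-t)^2}\bigg|_{\log|x|=\xi/(T-t)}\to\begin{cases}2(T+\mu)\xi^{-2},&\xi>T+\mu,\\0,&\xi<T+\mu,\end{cases}\tag{1.3}$$
$$\log u(0,t)=-\frac{2(T+\mu)+o(1)}{T-t}.\tag{1.4}$$

King [K] derived them formally for $\mu=0$. Daskalopoulos and del Pino [DP2] treated a class of radial data, obtaining cigar limits along subsequences. Daskalopoulos and Sesum [DS2] proved (1.2)–(1.4), with $\mu=0$, for bounded compactly supported data. Hui [H] extended this to bounded data that are radial and decreasing outside a ball, are no smaller inside that ball than near infinity, and satisfy
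$$u_0=\frac{2\mu(1+o(1))}{|x|^2\log^2|x|},\qquad R(\cdot,0)\ge-1/\mu .$$

To my knowledge these are the best results available. They rest on the bounds $R_{\max}\asymp(T-t)^{-2}$ of [DH] for such data, and [DS2, H] use the classification of eternal solutions in [DS1]. We use neither.

### New results

Let $u$ be any maximal solution. Its profile is described by an auxiliary flow that is still regular at time $T$. Fix $t_0\in(0,T)$ and a smooth $b\ge0$, $b\not\equiv0$, compactly supported in $\{|x|<1\}$. Let $\hat u$ be the maximal solution starting from $u(\cdot,t_0)+b$ at time $t_0$. It exists until $\hat T=T+\frac1{4\pi}\int b>T$.

Let $V(\zeta,t)$ be the mean of $|x|^2\hat u(x,t)$ over the circle $|x|=e^\zeta$. Define $W$, $\rho$ and $p$ by
$$W(\zeta)=V(\zeta,T),\qquad\int_{|x|>\rho(t)}\hat u(x,t)\,dx=4\pi(T-t),\qquad p(t)=V(\log\rho(t),t).$$
Up to asymptotic equivalence $W$ does not depend on the choices made. Indeed, we shall see that for $t$ near $T$,
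$$\limsup_{|x|\to\infty}\Big|\log\frac{|x|^2u(x,t)}{W(\log|x|)}\Big|\le C(T-t).\tag{1.5}$$

**Theorem A (all maximal solutions).** *As $t\uparrow T$ we have $\rho\to\infty$ and, uniformly in $x\in\mathbb R^2$,*
$$u(x,t)=\big(1+O(T-t)\big)\frac{W\big(\frac12\log(|x|^2+\rho^2)\big)}{|x|^2+\rho^2},\tag{1.6}$$
$$p(t)R(x,t)=\frac{4\rho^2}{|x|^2+\rho^2}+O(T-t).\tag{1.7}$$
*The rescaled flows $\rho^2p^{-1}u(\rho X,t+p\tau)$ converge in $C^\infty_{\rm loc}(\mathbb R^2\times\mathbb R)$ to the cigar $(|X|^2+e^{4\tau})^{-1}$. Moreover*
$$\liminf_{t\uparrow T}\,(T-t)^2R_{\max}(t)\ge2T.\tag{1.8}$$

By [GT], the finite-area plane is the only noncompact surface whose instantaneously complete Ricci flow has a finite lifespan. So Theorem A describes the final singularity of all such flows.

For a compact set $S$ with more than one point, let $\Omega$ be the unbounded component of $\mathbb C\setminus S$. Let $h_\Omega|dx|^2$ be its complete conformal metric of Gauss curvature $-1$. Near $\infty$ this metric equals $|dw|^2/(|w|\log|w|)^2$ in a conformal coordinate $w=x/\kappa+O(1)$, with $\kappa=\kappa(S)>0$. Thus
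$$|x|^2h_\Omega(x)=\frac{1+O(1/|x|)}{\log^2(|x|/\kappa)}.\tag{1.9}$$
If $S$ is connected, then $w$ is the exterior Riemann map and $\kappa$ is the logarithmic capacity of $S$.

**Theorem B (exact extinction law).** *Let $u_0$ have compact support $S$, and put $\rho_*(t)=\kappa(S)e^{t/(T-t)}$. Then, uniformly in $x\in\mathbb R^2$,*
$$u(x,t)=\frac{8T\,(1+o(1))}{(|x|^2+\rho_*^2)\log^2(|x|^2+\rho_*^2)}.$$
*Moreover,*
$$\|u(\cdot,t)\|_\infty\sim u(0,t)\sim\frac{2e^2}{T\kappa^2}(T-t)^2e^{-2T/(T-t)},\qquad R_{\max}(t)=\frac{2T+O(T-t)}{(T-t)^2}.$$

By comparison, (1.4) determines $u(0,t)$ only up to a factor $e^{o(1/(T-t))}$.

**Theorem C (optimal hypothesis).** *For any initial datum and any $\mu\ge0$, the following are equivalent:*

- (a) $u_0(\{|x|>r\})\log r\to4\pi\mu$ *as* $r\to\infty$;
- (b) $\zeta^2W(\zeta)\to2(T+\mu)$ *as* $\zeta\to\infty$;
- (c) $(T-t)^2R_{\max}(t)\to2(T+\mu)$ *as* $t\uparrow T$;
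- (d) *the inner limit (1.2) holds.*

*They imply (1.3) and (1.4), and (1.3) is then uniform outside any neighbourhood of $\xi=T+\mu$. Also, $R_{\max}=O((T-t)^{-2})$ as $t\uparrow T$ if and only if $u_0(\{|x|>r\})=O(1/\log r)$.*

**Theorem D (faster rates).** *Fix $T>0$. For all $\alpha>2$ and $a>0$ there is a smooth complete initial metric of bounded curvature and area $4\pi T$ with $R_{\max}\sim a(T-t)^{-\alpha}$. For every decreasing $\Lambda:(0,1)\to(0,\infty)$ there is one with $R_{\max}(t)\ge\Lambda(T-t)$ for all $t$ near $T$.*

In dimensions at least three, a continuum of Type II rates was constructed by Wu [W].

**Method.** We first show that the end of any maximal solution is a thin, almost rotationally symmetric tube. We then cap the tube of $\hat u$ with a cigar, working with the potential equation $\varphi_t=\log\Delta\varphi$, and construct barriers for the potential. The potential comes from Kähler–Ricci flow and was used on noncompact surfaces in [TY2]. Cusps capped by cigars appear, for a different problem, in [TY1].

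**Background.** We use three published results.

1. A smooth $w_0>0$ on $\mathbb R^2$ has a unique smooth evolution that is complete for positive times. It exists for time $\frac1{4\pi}\int w_0$, loses area at rate $4\pi$ when the area is finite, and lies above every smooth solution starting below $w_0$. If $w_0$ is complete with bounded curvature, the curvature stays bounded for a short time. See [GT, Theorems 1.1, 1.3, 1.6, 1.8].
2. A complete solution on $(0,T)$ satisfies $u_t\le u/t$ [C].
3. A solution lying between two positive constants on a parabolic cylinder has all derivatives bounded on a smaller cylinder [LSU]. We call this, together with the linear Schauder estimates, *interior estimates*.

A maximal solution is complete: by result 1 it lies below the complete flow starting from any of its time slices, and the two have the same area.

## 2. The end of a maximal solution

Write $x=e^{\zeta+i\theta}$, $v=|x|^2u$ and $\Delta_c=\partial_\zeta^2+\partial_\theta^2$. A bar denotes the mean in $\theta$. Put
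$$L=\overline{\log v},\qquad M(\zeta,t)=\int_\zeta^\infty\bar v\,d\zeta'.$$
Then
$$v_t=\Delta_c\log v\le v/t,\qquad\bar v_t=L_{\zeta\zeta},\qquad M_t=-L_\zeta,\tag{2.1}$$
where the last identity uses (1.1).

We need a local form of Yau's Schwarz lemma [Y]. Its use for lower bounds follows [GT].

**Lemma 2.1.** *Let $g=w|dx|^2$ be complete on $\mathbb C$ with Gauss curvature at least $-1$. If a hyperbolic domain $D$ contains the closed ball $\bar B_g(x_0,r)$, then $h_D(x_0)\le(1+2/r+8/r^2)\,w(x_0)$.*

*Proof.* The ratio $Q=h_D/w$ satisfies $\Delta_g\log Q\ge2Q-2$. Let $\eta=r^2-d_g(x_0,\cdot)^2$. On the ball, $|\nabla\eta|^2\le4r^2$, and Laplacian comparison gives $\Delta_g\eta\ge-4-2r$. At a maximum point of $\eta^2Q$, using Calabi's trick at cut points, we get
$$\eta^2Q\le\eta^2+(4+2r)\eta+4r^2\le r^4+2r^3+8r^2.\qquad\square$$

Fix $t_2<T$. Apply the lemma to $w=u(\cdot,t_2)/2t_2$, with $D=\{|x|>1\}$, $r=1$ and $|x_0|$ large. Since $u/t$ is nonincreasing in $t$, we obtain
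$$v\ge c(t_2)\,t\,\zeta^{-2}\qquad(\zeta\ge1,\ 0<t\le t_2).\tag{2.2}$$

**Lemma 2.2.** *Let $I\subset(0,T)$ be a compact interval. Uniformly for $t\in I$, we have $\bar v\to0$ as $\zeta\to\infty$. For $t\in I$ and large $\zeta$, we have $v\asymp\bar v$, $-L_\zeta\le M/t$, and*
$$|\partial_\zeta^i\partial_\theta^j\partial_t^k\log v|\le C_{ijk}\,\bar v^{(i+j)/2}\qquad(i+j+k\ge1).\tag{2.3}$$

*Proof.* We work on an interval $[a,a']\subset(0,T)$ containing $I$ in its interior. All estimates are uniform on it.

*Step 1: tails.* Let $\nu=v/t-v_t\ge0$. The function $L_\zeta+M/t$ has $\zeta$-derivative $-\bar\nu$, so it is nonincreasing. Its limit at $+\infty$ is nonnegative by (2.2), and nonpositive because $e^L\le\bar v$ is integrable. Hence $-L_\zeta\le M/t$.

By Dini's theorem, $M$ and $L_\zeta+M/t$ tend to zero uniformly. So $L_\zeta\to0$, and the $\nu$-mass of $\{\zeta'>\zeta\}$ tends to zero, both uniformly. Since $\int_\zeta^{\zeta+1}e^L\le M$, also $L\to-\infty$ uniformly. The total mass of $\nu$ is bounded because $L_\zeta(-\infty)=2$.

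*Step 2: estimates on circles.* On the cylinder let
$$G=-\frac1{2\pi}\log|1-e^{-|\zeta|+i\theta}|,$$
so that $-\Delta_c(G*k)=k-\bar k$. We have
$$-\frac{\log2}{2\pi}\le G\le\Gamma(\theta):=-\frac1{2\pi}\log|\sin(\theta/2)|,\qquad\|G(\zeta,\cdot)\|_{L^2}\le Ce^{-|\zeta|},$$
and $G$ is bounded for $|\zeta|\ge1$. The function $f=\log v-L$ satisfies
$$f=-G*v_t=G*\nu-t^{-1}G*v.\tag{2.4}$$
Indeed, the difference of the two sides is harmonic and has mean zero on each circle. By (2.2), its $L^1$ norm on $[\zeta,\zeta+1]\times S^1$ is $O(\log(2+|\zeta|))$. So all its Fourier modes vanish.

We now use the argument of Brezis and Merle [BM]. For large $\zeta$ the band $|\zeta'-\zeta|\le1$ has $\nu$-mass at most $1$, and (2.4) gives
$$f(\zeta,\theta)\le C+\int_{\rm band}\Gamma(\theta-\theta')\,\nu\,d\zeta'd\theta' .$$
By Jensen's inequality, $\int e^{2f}d\theta\le C\int e^{2\Gamma}d\theta<\infty$. Thus $\|v(\zeta,\cdot)\|_{L^2}\le Ce^L$ for large $\zeta$. These norms are therefore bounded over all $\zeta\in\mathbb R$. So $G*v$ is bounded, and (2.4) gives $f\ge-C$. In summary, for some $Z$ and all $\zeta\ge Z$,
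$$e^L\le\bar v\le Ce^L,\qquad v\ge ce^L,\qquad|G*v|\le C.\tag{2.5}$$

*Step 3: variation in $\zeta$.* By (2.1) and (2.5), $L_{\zeta\zeta}\le Ae^L$ on $[Z,\infty)$ for some $A$. Put $E=L_\zeta^2-2Ae^L$, so that $E_\zeta=2L_\zeta(L_{\zeta\zeta}-Ae^L)$. Suppose $E(\zeta_1)>0$.

If $L_\zeta(\zeta_1)<0$, then $E$ is nondecreasing to the right of $\zeta_1$, and $L_\zeta\le-E(\zeta_1)^{1/2}$ there. This contradicts Step 1. If $L_\zeta(\zeta_1)>0$, the same argument to the left gives $L_\zeta>0$ on $[Z,\zeta_1]$. This is impossible for large $\zeta_1$, since $L\to-\infty$.

Hence $|L_\zeta|\le Ce^{L/2}$ for large $\zeta$. Equivalently, $e^{-L/2}$ is Lipschitz in $\zeta$.

*Step 4: variation in $t$.* Fix a large $\zeta_1$ and a time $t_1$, and let $\ell=c_0e^{-L(\zeta_1,t_1)/2}$. For small fixed $c_0$, (2.2) gives $\ell\le\zeta_1/2$, and Step 3 gives $\bar v(\cdot,t_1)\asymp\ell^{-2}$ on $|\zeta-\zeta_1|\le\ell$.

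Take a cutoff $\chi$ supported in this interval, equal to $1$ on its middle half, with $|\chi'|\le C/\ell$. Then $Y(t)=\int\bar v\chi^2d\zeta$ satisfies
$$Y(t_1)\ge c/\ell,\qquad|Y'|=2\Big|\int L_\zeta\chi\chi'\Big|\le C(Y/\ell)^{1/2}.$$
So $Y\ge c'/\ell$ for $|t-t_1|\le\delta$, with $\delta$ uniform. At each such time $e^{-L/2}\le C\ell$ somewhere in the interval, and hence at $\zeta_1$ by Step 3. Thus $L(\zeta_1,t)\ge L(\zeta_1,t_1)-C$. Exchanging the two times and iterating shows that $L(\zeta_1,\cdot)$ has bounded oscillation on $[a,a']$.

*Step 5: conclusion.* Integrating (2.4) in time gives
$$\int_a^tf\,dt'=G*(v(a)-v(t))\le C.$$
By (2.1) and Step 4, $f(t)\le f(t')+C$ for $a\le t'\le t$. Hence $f(t)\le C+C/(t-a)$, and $v\asymp e^L$ for times near $I$.

Lift $v$ to the universal cover of the cylinder. The function $\ell^2v((\zeta_1,\theta_1)+\ell X,t)$ solves the same equation. It lies between two positive constants for $|X|\le1$ and $t$ near $I$. Interior estimates give (2.3). $\square$

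We record three consequences, for $t\in I$ and large $\zeta$. First,
$$|\partial_\zeta^i\partial_t^k\bar v|\le C\bar v^{1+i/2}.\tag{2.6}$$
Second, a function of mean zero on $S^1$ is bounded by a multiple of the supremum of any of its derivatives. Taking $j$ large in (2.3) and using $\log\bar v-L=\log\overline{e^f}$, we get, for all $i$ and $N$,
$$|\partial_\zeta^i(\log v-L)|+|\partial_\zeta^i(\log\bar v-L)|\le C\bar v^N.\tag{2.7}$$
Third, $\bar v(\zeta+r)\ge(\bar v(\zeta)^{-1/2}+Cr)^{-2}$ for $r\ge0$, by (2.6). Integrating in $r$ gives
$$\bar v\le CM^2.\tag{2.8}$$

All of this also applies to $\hat u$ on compact subintervals of $(t_0,\hat T)$. We write $\hat v,\hat L,\hat M$ for the corresponding quantities; the mean of $\hat v$ is $V$. Fix $t_*\in(t_0,T)$. For $t\in[t_*,T]$ and large $\zeta$, (2.6) gives
$$V(\zeta,t)=e^{O(T-t)}W(\zeta).\tag{2.9}$$

## 3. The potential near infinity

Define
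$$\varphi(x,t)=\frac1{2\pi}\int\log\frac{|x-x'|}{|x'|}\,u(x',t_0)\,dx'+\int_{t_0}^t\log u\,dt',\qquad\psi=\int_{t_0}^t\log\frac{\hat u}u\,dt'.$$
Then $\Delta\varphi=u$, $\varphi_t=\log\Delta\varphi$ and $\Delta\psi=\hat u-u-b$. Also $\psi\ge0$, since $\hat u\ge u$.

Put $F=\bar\varphi+\bar\psi$. For $\zeta>0$,
$$F_{\zeta\zeta}=V,\qquad F_\zeta=2(T-t)-\hat M,\qquad F_t=\hat L-2\zeta.\tag{3.1}$$
In particular, $F$ extends smoothly past $t=T$.

**Lemma 3.1.** *For each $t_2<T$ and each $N$, we have $|\psi|+|\varphi-F|\le C\bar v^N\le CV^N$ for $t\in[t_0,t_2]$ and large $\zeta$. For each $t\in(t_0,T)$, $\hat v/v\to1$ as $\zeta\to\infty$.*

*Proof.* By Lemma 2.2, $\hat u(\cdot,t_0)\le A_0/(1+|x|^2)$ for some $A_0$. Comparison with the complete solution $A_0/(e^{4(t-t_0)/A_0}+|x|^2)$ gives $\hat v\le A_0$. With (2.2), this yields $\psi=O(\log\zeta)$.

For $\zeta>0$,
$$\psi_t=\log(\hat v/v)\le(\hat v-v)/v=v^{-1}\Delta_c\psi .$$
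By Lemma 2.2, for large $A$ the functions
$$e^{At}\big(C\,\bar v(\zeta,t_0)^N+\delta\zeta\big)\tag{3.2}$$
are supersolutions of this linear equation on a half-cylinder $\zeta\ge Z$. Choose $C$ so that they dominate $\psi$ on $\zeta=Z$, apply the maximum principle, and let $\delta\downarrow0$. This proves the bound on $\psi$.

At time $t_0$ we have $\varphi-\bar\varphi=-G*(v-\bar v)$. This is $O(\bar v^N)$ by (2.7), because $G$ decays exponentially, $(\log\bar v)_\zeta\to0$ and $\bar v\ge c\zeta^{-2}$. The time derivative of $\varphi-\bar\varphi$ is $\log v-L=O(\bar v^N)$. This bounds $\varphi-F=\varphi-\bar\varphi-\bar\psi$.

Finally, $\psi\to0$ at infinity, and $\psi_{tt}$ is bounded on compact subintervals of $(t_0,T)$ by (2.3). So $\log(\hat v/v)=\psi_t\to0$. $\square$

Lemma 3.1, (2.7) and (2.9) prove (1.5).

## 4. Barriers

From now on $\varepsilon=T-t$. Fix $Z$ so large that the estimates of Section 2 hold for $\hat u$, and $V\le\frac12$, on $[Z,\infty)\times[t_*,T]$.

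Call a smooth function $\mathcal F$ on this set *admissible*, with constant $C_0$, if $P=\mathcal F_{\zeta\zeta}$ satisfies
$$\tfrac12V\le P\le2V,\qquad|P_\zeta|\le C_0P^{3/2},\qquad|P_t|\le C_0P,$$
$$|\mathcal F_{\zeta t}+2|\le C_0P^{1/2},\qquad\mathcal F_\zeta(\infty,t)=2\varepsilon .$$
Put $\mathcal E[\mathcal F]=\mathcal F_t-\log P+2\zeta$. By (3.1) and Section 2, $F$ is admissible and $\mathcal E[F]=O(V^3)$.

In §4.1, all constants and the required smallness of $\varepsilon$ depend only on $C_0$, $Z$ and $V$.

### 4.1 Capping an admissible function

For small $\varepsilon$ there is a unique $\sigma(t)$ with $\mathcal F_\zeta(\sigma,t)=0$, that is, $\int_\sigma^\infty P=2\varepsilon$. It tends to infinity as $t\uparrow T$. Define
$$p=P(\sigma,t),\qquad s=\tfrac12\log(|x|^2+e^{2\sigma}),\qquad y=s-\sigma,\qquad q=1-e^{-2y}=|x|^2e^{-2s}.$$
For $\mathcal F=F$ we have $\sigma=\log\rho$, and $p$ is as in Theorem A.

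The proof of (2.8) gives $P\le C\varepsilon^2$ on $[\sigma,\infty)$. Differentiating the definitions of $\sigma$ and $p$ then gives
$$p\sigma'=2+O(\varepsilon),\qquad p'=O(\varepsilon).\tag{4.1}$$

In the rest of §4.1, $\mathcal F$ and its derivatives, including $P$, are evaluated at $(s,t)$. Since $|(\log P)_\zeta|\le C\varepsilon$ on $[\sigma,\infty)$,
$$|\log(P/p)|\le C\varepsilon y\le y,\qquad|P-p|+|\mathcal F_\zeta-py|\le C\varepsilon e^y\min(p,P).\tag{4.2}$$
Since $P^{-1/2}$ is Lipschitz in $\zeta$,
$$|p/P-1|>\tfrac18\quad\Longrightarrow\quad y\ge cP^{-1/2}.\tag{4.3}$$

The *cap* of $\mathcal F$ is the following smooth function of $x\in\mathbb R^2$ and $t$:
$$\Phi=\mathcal F(s,t)+p\,\gamma(y),\qquad\gamma(y)=-\int_y^\infty\frac{z\,dz}{e^{2z}-1}.$$
We have
$$s_\zeta=q,\qquad q_\zeta=2qe^{-2y},\qquad s_t=e^{-2y}\sigma',\qquad y_t=-q\sigma',\qquad q\gamma'=ye^{-2y}.$$
These give the exact identities
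$$\Delta\Phi=e^{-2s}\big[P+e^{-2y}\big(p-P+2(\mathcal F_\zeta-py)\big)\big],$$
$$\Phi_t=\mathcal F_t+\sigma'e^{-2y}(\mathcal F_\zeta-py)+p'\gamma(y).$$
By (4.1), (4.2) and $|\gamma|+|\gamma'|\le Ce^{-y}$,
$$\Delta\Phi=e^{-2s}P\,\big(1+O(\varepsilon e^{-y})\big),\qquad\Phi_t=\mathcal F_t+O(\varepsilon e^{-y}).\tag{4.4}$$

Write $\mathcal N[\Psi]=\Psi_t-\log\Delta\Psi$, and let $k=\varepsilon pe^{-y}$.

**Lemma 4.1.** *There are $B>0$ and $t_1<T$, depending only on $C_0,Z,V$, with the following property for either sign. If $\mathcal F$ is admissible and $\pm\mathcal E[\mathcal F]\ge P^3$, then $\Psi=\Phi\pm Bk$ satisfies $\Delta\Psi>0$ and $\pm\mathcal N[\Psi]>0$ on $\mathbb R^2\times[t_1,T)$.*

*Proof.* Put $r=p/P$ and $\Xi=\Delta k/\Delta\Phi$. Direct differentiation gives $\Delta k=e^{-2s}(3q-2)k$. By (4.1), (4.4) and $p\le C\varepsilon^2$,
$$k_t=\varepsilon e^{-y}(2q+O(\varepsilon)),\qquad\Xi=\varepsilon e^{-y}r(3q-2)(1+O(\varepsilon)).$$
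In particular $|\Xi|\le3\varepsilon$, by (4.2). If $6B\varepsilon\le1$, then $\Delta\Psi>0$, and (4.4) gives
$$\pm\mathcal N[\Psi]\ge P^3-C\varepsilon e^{-y}+B(k_t-\Xi)-B^2\Xi^2.\tag{4.5}$$

Suppose first that $|r-1|\le\frac18$. Then
$$2q-r(3q-2)=2-q-(r-1)(3q-2)\ge\tfrac34,$$
so $k_t-\Xi\ge\frac12\varepsilon e^{-y}$. Choose $B$ large and then $\varepsilon$ small. The last three terms of (4.5) then have nonnegative sum.

Suppose instead that $|r-1|>\frac18$. By (4.3) and $r\le1/P$, those three terms are bounded in absolute value by $C_BP^{-1}\exp(-cP^{-1/2})$. Since $P\le C\varepsilon^2$, this is less than $P^3/2$ for small $\varepsilon$. $\square$

### 4.2 Trapping the potential

From here on $\Phi,\sigma,p,s,y$ refer to $F$. Put $\omega(x,t)=V(s,t)$.

**Proposition 4.2.** *For $t$ near $T$, we have $|\varphi-\Phi|\le C\varepsilon\omega$ on $\mathbb R^2$.*

*Proof.* For $K\ge1$ let
$$H(\zeta,t)=\delta e^{A(t-T)}\log\big(1+KW(\zeta)^2\big).$$
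This function becomes large as $K\to\infty$, while its $\zeta$-derivatives stay small. Indeed, every derivative of $z\mapsto\log(1+e^z)$ is bounded by a multiple of $\min\{1,\log(1+e^z)\}$. So (2.6) gives
$$|\partial_\zeta^jH|\le C\min(\delta,H)\,V^{j/2}\qquad(j=1,2,3),\tag{4.6}$$
with $C$ independent of $\delta$, $A$ and $K$.

Fix $\delta$ so small that $|H_{\zeta\zeta}|\le V/2$. Then $|\log(1\pm H_{\zeta\zeta}/V)|\le C_1H$. Fix $A=C_1+1$. The functions $F^\pm=F\pm H$ are admissible with a constant independent of $K$, and
$$\pm\mathcal E[F^\pm]\ge H-CV^3 .$$
We have $H\ge cV^2$ for all $K\ge1$. After enlarging $Z$, independently of $K$, the right side is therefore at least $(2V)^3$.

Lemma 4.1 now gives a supersolution and a subsolution $\Psi^\pm=\Phi^\pm\pm Bk^\pm$ on $[t_1,T)$, where *$t_1$ is independent of $K$*. Superscripts $\pm$ denote the objects attached to $F^\pm$.

Next we choose $K$. Because $F^\pm_{\zeta\zeta}\le2V$, the points $\sigma^\pm(t_1)$ lie in a bounded interval independent of $K$. At time $t_1$ we claim that
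$$|\varphi-F(s^\pm,t_1)-p^\pm\gamma(y^\pm)|\le C_2W(s^\pm)^2\quad\text{on }\mathbb R^2,$$
with $C_2$ independent of $K$. This is clear for bounded $x$. For large $|x|$ it follows from Lemma 3.1, since $s^\pm-\zeta$ and $\gamma(y^\pm)$ are $O(e^{-\zeta})$, $F_\zeta$ is bounded, and $W\ge c\zeta^{-2}$.

By concavity, $\log(1+KW^2)\ge W^2\log(1+K)$. We can therefore fix $K$ so large that $\Psi^-\le\varphi\le\Psi^+$ at time $t_1$.

By Lemma 3.1, $\varphi-\Psi^\pm\to0$ as $|x|\to\infty$, uniformly on compact subintervals of $[t_1,T)$. At a positive space-time maximum of $\varphi-\Psi^+$ we would have $0=\mathcal N[\varphi]\ge\mathcal N[\Psi^+]>0$. The same argument applies to $\Psi^--\varphi$. Hence
$$\Psi^-\le\varphi\le\Psi^+\quad\text{on }\mathbb R^2\times[t_1,T).$$

It remains to compare $\Psi^\pm$ with $\Phi$. Now that $K$ is fixed, $|\partial_\zeta^jH|\le CV^{2+j/2}$ for $0\le j\le2$. Thus $F^\pm_\zeta(\sigma,t)=O(p^{5/2})$, while $F^\pm_{\zeta\zeta}\ge p/4$ on $[\sigma-1,\sigma+1]$ for small $\varepsilon$. It follows that
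$$|\sigma^\pm-\sigma|+|y^\pm-y|\le Cp^{3/2},\qquad|s^\pm-s|\le Cp^{3/2}e^{-2y},\qquad|p^\pm-p|\le Cp^3.$$
Therefore
$$|\Psi^\pm-\Phi|\le C\big(p^{3/2}e^{-y}+\omega^2+\varepsilon pe^{-y}\big)\le C\varepsilon\omega,$$
where we used $pe^{-y}\le\omega$ and $p,\omega\le C\varepsilon^2$. $\square$

## 5. Proof of Theorem A

Let $U=e^{-2s}\omega$. By (4.4), $\Phi_t=\log U+O(\varepsilon)$, whereas $\varphi_t=\log u$. We must differentiate the estimate of Proposition 4.2 in time.

**Local comparison with an exact cigar.** Fix a point $(x_1,t')$ with $t'$ near $T$. Let $s_1,y_1,\omega_1$ be the values of $s,y,\omega$ there. Rescale by
$$x=x_1+e^{s_1}X,\qquad t=t'+\omega_1\tau,\qquad\tilde u=e^{2s_1}u/\omega_1,$$
on $Q=\{|X|\le\frac12,\ |\tau|\le1\}$. Then $\tilde u_\tau=\Delta\log\tilde u$. Since $\omega_1\le C(T-t')^2$, the values of $\varepsilon$ on $Q$ are comparable to one another.

Let $X_1=e^{-s_1}x_1$, so that $|X_1|^2+e^{-2y_1}=1$. The exact solution
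$$U_c=\big(|X+X_1|^2+e^{4\tau-2y_1}\big)^{-1}$$
lies between two universal positive constants on $Q$. We claim that
$$\omega=(1+O(\varepsilon))\,\omega_1,\qquad e^{2s_1}U/\omega_1=(1+O(\varepsilon))\,U_c\quad\text{on }Q.\tag{5.1}$$

By (4.1) and (4.2), $\omega s_t=2e^{-2y}+O(\varepsilon)$. Hence $\omega_t=V_t+V_\zeta s_t=O(\varepsilon)$. At $\tau=0$ we have $|s-s_1|\le\log2$, and $|(\log V)_\zeta|\le C\varepsilon$ on $[\sigma,\infty)$. These facts prove the first claim.

For the second, $J=e^{2(s-s_1)}$ equals $1/U_c$ at $\tau=0$ and satisfies
$$J_\tau=4(J-|X+X_1|^2)+O(\varepsilon J).$$
Gronwall's inequality gives $J=1/U_c+O(\varepsilon)$, which proves (5.1).

**Proof of (1.6).** Let $h=\log(\tilde u/U_c)$. Proposition 4.2 and (5.1) give
$$\Big|\int_{\tau_1}^{\tau_2}h(X,\tau)\,d\tau\Big|\le C\varepsilon\qquad(|X|\le\tfrac12,\ \tau_1,\tau_2\in[-1,1]).\tag{5.2}$$
The inequality $u_t\le u/t$ gives $h_\tau\le C$. Applying (5.2) on $[\tau-\frac12,\tau]$ and on $[\tau,\tau+\frac12]$ shows that $|h|\le C$ for $|\tau|\le\frac12$.

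Interior estimates now bound all derivatives of $h$ on $Q'=\{|X|\le\frac14,\ |\tau|\le\frac14\}$. There $h$ solves the linear equation
$$h_\tau=\tilde u^{-1}\Delta h+(\log U_c)_\tau\,\frac{e^{-h}-1}{h}\,h,$$
which is uniformly parabolic with uniformly smooth coefficients.

Let $d$ be the parabolic distance to $\partial Q'$, and let $\Sigma=\max_{Q'}d^2|h|$. Within parabolic distance $d/4$ of a given interior point, Schauder estimates give $|h_\tau|\le C\Sigma d^{-4}$. Apply (5.2) on a time interval of length $\lambda d^2$ through that point, with $\lambda\le1/16$. This gives
$$d^2|h|\le C\varepsilon/\lambda+C\lambda\Sigma .$$
For small fixed $\lambda$ we conclude that $\Sigma\le C\varepsilon$. So $h$ and $h_\tau$ are $O(\varepsilon)$ at the origin. As $(x_1,t')$ was arbitrary,
$$u=(1+O(\varepsilon))\,e^{-2s}\omega,\qquad\omega R=4e^{-2y}+O(\varepsilon).\tag{5.3}$$

The first formula and (2.9) give (1.6). Together with (4.1) and (4.2), it also gives locally uniform convergence of the rescaled flows to the cigar. Interior estimates make this convergence smooth.

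**Proof of (1.7).** Note that $e^{-2y}=\rho^2/(|x|^2+\rho^2)$. Where $p\le2\omega$, (1.7) follows from (5.3) and (4.2).

Consider a point $(\zeta,\theta,t)$ where $p>2\omega$. By (4.3), $y\ge c\,\omega^{-1/2}\ge c'/\varepsilon$. Put $\ell=(p/\omega)^{1/2}$. Then $\ell\le C\varepsilon y$ and $\ell\omega^{1/2}\le C\varepsilon$.

For $|\zeta'-\zeta|\le\ell$ and $|t'-t|\le p$, (4.1) gives $\zeta'-\sigma(t')\ge y/2$. So (5.3) and (2.6) give $v=(1+O(\varepsilon))\omega$ at all these points. On the universal cover of the cylinder,
$$\omega^{-1}v\big((\zeta,\theta)+\ell X,\ t+p\tau\big)$$
is therefore a solution equal to $1+O(\varepsilon)$ on a unit cylinder. Interior estimates yield $pR=O(\varepsilon)$ at our point. Since also $e^{-2y}=O(\varepsilon)$, (1.7) follows.

**Proof of (1.8).** Put $\mathcal M(\zeta)=\int_\zeta^\infty W$. By (2.9), $\mathcal M(\sigma)=2\varepsilon(1+O(\varepsilon))$. So (1.7) gives
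$$(T-t)^2R_{\max}(t)=(1+O(\varepsilon))\frac{\mathcal M(\sigma)^2}{W(\sigma)}.\tag{5.4}$$
For fixed $t<T$, Lemma 2.2, (2.7) and (2.8) give $-\bar v_\zeta\le\bar v\,(M/t+CM^2)$. Integrating from $\zeta$ to $\infty$ gives $\bar v\le(1+o(1))M^2/2t$. Use (1.5) and let $t\uparrow T$. This yields $\liminf_{\zeta\to\infty}\mathcal M^2/W\ge2T$, and (5.4) proves (1.8). $\square$

## 6. Proof of Theorem B

We include a proof of the following short-time fact for completeness.

**Lemma 6.1.** *On $\Omega$ we have $u\le2t\,h_\Omega$, and $u/2t\to h_\Omega$ locally uniformly as $t\downarrow0$.*

*Proof. Upper bound.* Locally $u\ge ct$, and $u$ has bounded mass. So $\psi_0=\int_0^t\log u\,dt'$ is locally integrable. In $\Omega$ it satisfies $\Delta\psi_0=u(\cdot,t)\ge0$ in the sense of distributions.

Since $u(t')\ge(t'/t)u(t)$ for $t'\le t$, we have $\psi_0\ge t(\log u(t)-1)$. The mean value inequality and Jensen's inequality give
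$$u(x,t)\le e\sup_{t'\le t}\frac1{\pi\delta^2}\int_{B_\delta(x)}u(\cdot,t')$$
for almost every $x$ with $\bar B_\delta(x)\subset\Omega$. Thus $u\to0$ locally uniformly in $\Omega$ as $t\downarrow0$.

Lift the flow to the universal cover $\mathbb D$ of $\Omega$. On $\{|z|<a\}$, $a<1$, compare it with the solution $(2t+\eta)\,4a^2/(a^2-|z|^2)^2$. Letting $\eta\downarrow0$ and $a\uparrow1$ gives $u\le2t\,h_\Omega$.

*Lower bound.* The metrics $g_t=(u/2t)|dx|^2$ are complete, have Gauss curvature at least $-1$, and increase as $t\downarrow0$. Fix $x_0\in\Omega$ and $r>0$, and let $D_t=B_{g_t}(x_0,r+1)$. For small $t$ these domains lie in a fixed bounded set. Their $g_t$-areas are bounded, by Bishop's inequality.

The $g_t$-area of any Euclidean disc centred on $S$ tends to infinity. So no such disc is contained in $D_t$ once $t$ is small.

Let $\pi_t:\mathbb D\to D_t$ be universal covering maps with $\pi_t(0)=x_0$, and let $\pi_0$ be a subsequential limit as $t\downarrow0$. If $\pi_0$ took a value in $S$, it would be nonconstant. By Rouché's theorem, $D_t$ would then contain a fixed disc about that value along the subsequence, which is impossible. Hence $\pi_0(\mathbb D)\subset\Omega$, and Schwarz–Pick gives $h_\Omega(x_0)|\pi_0'(0)|^2\le4$.

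Since $h_{D_t}(x_0)=4/|\pi_t'(0)|^2$, we get $\liminf_{t\downarrow0} h_{D_t}(x_0)\ge h_\Omega(x_0)$. Apply Lemma 2.1 and let $r\to\infty$. This gives $\lim_{t\downarrow0} u(x_0,t)/2t\ge h_\Omega(x_0)$. Dini's theorem makes the convergence locally uniform. $\square$

Fix $\eta>0$ and consider the exact solutions on a half-cylinder
$$c_\pm(\zeta,t)=\frac{2t}{(\zeta-\log\kappa\mp\eta)^2}.$$
By (1.9), there is a large $Z$ such that $c_-<2t|x|^2h_\Omega<c_+$ for $\zeta\ge Z$. By Lemma 6.1, there is a time $a\in(0,t_0)$ at which $v>c_-$ on $\zeta=Z$ and $v\le c_+$ on $\zeta\ge Z$.

At time $a$, the function $w=\log(c_-/v)$ is bounded above by (2.2). Wherever $w>0$, it satisfies $\Delta_cw\ge(c_--v)/a>0$. So $w-\delta(\zeta-Z)$ has no positive maximum, for any $\delta>0$. Hence
$$c_-\le v\le c_+\qquad(\zeta\ge Z,\ t=a).$$

On $\zeta\ge Z$, let $\tilde v=v$ for $a\le t\le t_0$ and $\tilde v=\hat v$ for $t_0\le t\le T$. This is a continuous, piecewise smooth solution with $c\zeta^{-2}\le\tilde v\le C$. The functions $w_\pm=\pm\log(\tilde v/c_\pm)$ satisfy
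$$\partial_tw_\pm=\tilde v^{-1}\Delta_cw_\pm\pm t^{-1}(c_\pm/\tilde v-1).$$
The last term is negative wherever $w_\pm>0$.

For large $A$, the function $Ce^{At}\zeta^{-2}+\delta\zeta$ is a supersolution of $\partial_t-\tilde v^{-1}\Delta_c$. Choose $C$ so that it dominates $w_\pm$ on $\zeta=Z$, apply the maximum principle, and let $\delta\downarrow0$. We obtain $w_\pm\le C_\eta\zeta^{-2}$, and thus
$$e^{-C_\eta/\zeta^2}c_-\le V\le e^{C_\eta/\zeta^2}c_+\qquad(t_0\le t\le T).$$

In particular $W=2T\zeta^{-2}(1+O(1/\zeta))$. Integrating in $\zeta$ gives
$$\big|2t/\hat M-(\zeta-\log\kappa)\big|\le\eta+C_\eta/\zeta .$$
Take $\zeta=\sigma(t)$, where $\hat M=2(T-t)$. Since $\eta$ is arbitrary,
$$\log\rho(t)=\log\kappa+\frac t{T-t}+o(1).$$
Substituting these expressions for $W$ and $\rho$ into (1.6) and (5.4) proves Theorem B. $\square$

## 7. Proof of Theorem C

Put $M(\zeta,0)=u_0(\{|x|>e^\zeta\})/2\pi$. Let $m^+(t)$ and $m^-(t)$ be the upper and lower limits of $\zeta M(\zeta,t)$ as $\zeta\to\infty$. Condition (a) says that $m^\pm(0)=2\mu$.

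**Step 1: continuity at $t=0$.** For $0<\eta\le1$ choose a smooth nondecreasing $\chi$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[1+\eta,\infty)$, with $|\chi''|\le C_\eta\sqrt\chi$. The fourth power of a standard cutoff will do. For $\lambda\ge1$ put
$$Y_\lambda(t)=\lambda\int\bar v(\zeta,t)\chi(\zeta/\lambda)\,d\zeta .$$
It extends continuously to $t=0$, by weak convergence and (1.1), and
$$\lambda M((1+\eta)\lambda,t)\le Y_\lambda(t)\le\lambda M(\lambda,t).$$
By (2.1) and $\int\chi''=0$,
$$Y_\lambda'=\int\big(L(\lambda\xi,t)+2\log\lambda\big)\chi''(\xi)\,d\xi .$$
For $t\le T/2$ and $\xi\in[1,2]$, the bracket lies between $\log(ct)$ and $2\lambda\bar v^{1/2}$, by (2.2) and Jensen's inequality. Cauchy–Schwarz gives $|Y_\lambda'|\le C_\eta(1+|\log t|+Y_\lambda^{1/2})$. Therefore, uniformly in $\lambda$,
$$\Big|\sqrt{1+Y_\lambda(t)}-\sqrt{1+Y_\lambda(0)}\Big|\le C_\eta\,t(1+|\log t|).$$
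So $m^+(0)$ is finite if and only if $m^+(T/2)$ is. In that case, letting $\lambda\to\infty$, $t\downarrow0$ and $\eta\downarrow0$ in this order gives
$$m^\pm(t)\to m^\pm(0)\quad\text{as }t\downarrow0.\tag{7.1}$$

**Step 2: the boundedness criterion, and (b)⇔(c)⇔(d).** By (1.5) and (2.6), $\bar v(\cdot,t)\asymp W$ at infinity, locally uniformly for $t\in(0,T)$. So $m^+(0)<\infty$ if and only if $\mathcal M=O(1/\zeta)$. We also have
$$c\zeta^{-2}\le W\le C\mathcal M^2,\qquad(1/\mathcal M)'=W/\mathcal M^2 .$$
Hence $\mathcal M=O(1/\zeta)$ if and only if $\mathcal M^2/W$ is bounded, and in that case $W\asymp\zeta^{-2}$. Likewise, (b) holds if and only if $\mathcal M^2/W\to2(T+\mu)$.

The function $\sigma$ is continuous and tends to infinity. So (5.4) proves (b)⇔(c) and the last assertion of the theorem.

Let $\lambda(t)=\beta/\rho^2$. By (5.3), (1.7) and (4.2),
$$\lambda=\tfrac14\varepsilon^2R_{\max}\,(1+O(\varepsilon)),\qquad\frac{u(\beta^{1/2}X,t)}{u(0,t)}=(1+O(\varepsilon))\,(1+\lambda|X|^2)^{-1+O(\varepsilon)}.$$
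This proves (c)⇔(d).

**Step 3: (a)⇔(b).** Under either assumption, $W\asymp\zeta^{-2}$. Put $z=\log\zeta$ and $m(z,t)=\zeta M(\zeta,t)$. Then $m-m_z=\zeta^2\bar v\asymp1$. By (2.6), all derivatives of $m$ are bounded for large $z$, locally uniformly in $t$. By (2.1) and (2.7),
$$m_t=2+\frac{m_{zz}-m_z}{m-m_z}+o(1)\qquad(z\to\infty).$$
The same holds for $\hat m=\zeta\hat M$ on $(t_0,\hat T)$.

Given $z_n\to\infty$, pass to a subsequence along which $m(z_n+\cdot,\cdot)$ and $\hat m(z_n+\cdot,\cdot)$ converge smoothly on compact sets. By Lemma 3.1 the two limits agree for $t_0<t<T$. They therefore define one function $m_\infty$ on $\mathbb R\times(0,\hat T)$.

The function $j=m_\infty-2(t+\mu)$ solves
$$j_t=a\,(j_{zz}-j_z),\qquad a=(m_\infty-\partial_zm_\infty)^{-1}.$$
On compact time intervals, $a\asymp1$, and $a$, $j$ and all their derivatives are bounded.

Assume (a). For $t<T$ we have $m^-(t)\le m_\infty(\cdot,t)\le m^+(t)$. So (7.1) gives $\sup_z|j|\to0$ as $t\downarrow0$, and the maximum principle gives $j\equiv0$. As the sequence $z_n$ was arbitrary,
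$$\zeta^2W=(\hat m-\hat m_z)(z,T)\to2(T+\mu),$$
which is (b).

Assume (b). Then $j(\cdot,T)=0$. We use the backward uniqueness theorem of Lions and Malgrange [LM] in the following form. Suppose that $a\asymp1$ has bounded first derivatives, that $w\in C^1([t',T];H^2(\mathbb R))$ satisfies $|w_t-(aw_z)_z|\le C(|w|+|w_z|)$, and that $w(T)=0$. Then $w\equiv0$.

Applied to $w=j/\cosh z$, this gives $j=0$ for $0<t\le T$. Hence $m^\pm(t)=2(t+\mu)$ for $0<t<T$, and (7.1) gives (a).

**Step 4: the outer limit.** Under (b), the relation $\mathcal M(\sigma)\sim2\varepsilon$ gives $(T-t)\log\rho\to T+\mu$. Inserting this and (b) into (1.6) gives (1.4), and gives (1.3) with the stated uniformity. $\square$

## 8. Proof of Theorem D

Let $\phi$ be smooth, positive and increasing on $(0,1]$, with $\phi,\phi',\phi''\to0$ at $0$. Solve $M_0'=-\phi(M_0)$ with $M_0(0)=1$. Choose a smooth $u_0>0$ of mass $4\pi T$ such that $v_0=|x|^2u_0$ equals $\phi(M_0(\zeta))$ for large $\zeta$.

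The curvature there is $-\phi''(M_0)$, which tends to zero. The metric is complete, because $\phi(m)=o(m^2)$ gives
$$\int^\infty\sqrt{v_0}\,d\zeta=\int_0\frac{dm}{\sqrt{\phi(m)}}=\infty .$$

Fix $t_2\in(t_0,T)$. By background result 1 and (2.3), the curvature is bounded on $[0,t_2]$. So $v\asymp\bar v(\cdot,t_0)$ for large $\zeta$ on this whole time interval.

The curvature satisfies $R_t=v^{-1}\Delta_cR+R^2$, which we regard as a linear equation with bounded zeroth-order coefficient. Given $\eta>0$, compare $\pm R$ with the sum of $\eta e^{At}$ and the barrier (3.2), taking $N=1$ and $A$ large independently of $\eta$. Letting $\delta\downarrow0$ gives
$$|R|\le e^{At}\big(\eta+C_\eta\bar v(\zeta,t_0)\big).$$
Thus $R\to0$ at infinity, uniformly on $[0,t_2]$, and so $v/v_0\to1$ at infinity. By (1.5), $W\sim v_0$.

Consequently $M_0(\sigma)\sim\mathcal M(\sigma)\sim2(T-t)$, and (1.7) gives
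$$R_{\max}(t)=\frac{4+o(1)}{\phi\big((2+o(1))(T-t)\big)}.$$

For the first assertion, take $\phi(m)=2^{2-\alpha}m^\alpha/a$.

For the second, take $\phi''$ smooth, positive and increasing, with $\phi''(m)\le\min\{m,1/\Lambda(m/3)\}$, and integrate twice from $0$. Then $\phi\le\phi''$ on $(0,1]$. For $t$ near $T$ we obtain
$$R_{\max}(t)\ge1/\phi(3(T-t))\ge\Lambda(T-t).\qquad\square$$
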